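\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\epsilon}
\newcommand{\tG}{\widetilde G}
\newcommand{\tR}{\widetilde R}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\poly}{poly}

\title{Simulating Quantum Walks on Trees and\\ Applications to Matching Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
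\maketitle

\begin{abstract}
We consider the classical simulation of a quantum walk on an exponentially large tree, and determine its cost up to the constant in the exponent. If the duration of the walk, the degree, the coin dimension and the inverse error are at most $n$, then the output of the walk can be sampled in time $n^{O(\log n)}$. Some walks require $n^{\Omega(\log n)}$ classical queries. In particular, the decision tree algorithm of Farhi and Gutmann (1998) never gives an exponential speedup, which settles the question left open by their work.

The algorithm also applies to the tree of self-avoiding paths in a graph. It gives a randomized quasi-polynomial approximation scheme for the matching polynomial of an arbitrary graph at every complex activity off the negative real axis. It also finds all roots of that polynomial to inverse polynomial accuracy in quasi-polynomial time.
\end{abstract}

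\section{Introduction}

Let $\cT$ be a tree with root $o$, presented by an oracle that lists the children of a vertex. Let $H$ be a Hermitian matrix supported on the edges of $\cT$ and the diagonal, such as the Laplacian. The quantum walk of duration $t$ outputs the vertex $v$ with probability
\[ |\bra v e^{-itH}\ket o|^2. \]
On a tree of bounded degree a quantum computer runs this walk with $\poly(t)$ queries, although it may spread over $2^{\Theta(t)}$ vertices.

Farhi and Gutmann \cite{FG98} introduced the continuous-time quantum walk in this setting, as a way to find a deep node of a decision tree. They exhibited trees that it crosses exponentially faster than the random walk. They also pointed out that other classical algorithms solve their examples in polynomial time. This left the following question.

\begin{problem}\label{prob:main}
Can a quantum walk on a tree be exponentially faster than every classical algorithm with the same oracle?
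\end{problem}

On graphs with cycles the answer is yes, by the welded trees of Childs et al.\ \cite{CCD03}. On trees there are polynomial speedups for formula evaluation \cite{FGG08} and backtracking \cite{Mon18}. Zhan, Kimmel and Hassidim \cite{ZKH12} went from $n^{\Omega(\log\log n)}$ classical queries to $\poly(n)$ quantum ones for formula trees with a promise. The best general simulation that we know of explores the tree to depth $\Theta(t)$ and takes exponential time. For general sparse matrices an exponential cost is unavoidable \cite{CCD03,MS24}.

A related problem appears in the work of Anari, Oveis Gharan, Saberi and Srivastava \cite{AOSS18}. They show that, because of real-rootedness, logarithmically many top coefficients of a polynomial locate its largest root within a constant factor. The walk is governed by the function $\bra o(z-H)^{-1}\ket o$, which is a ratio of real-rooted polynomials. However, we need its values at distance $1/\poly(t)$ from the roots. The lower bounds of \cite{AOSS18} show that such resolution takes polynomially many coefficients, and that inverse polynomial noise makes them useless.

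We use the top coefficients only to gain a constant factor, and then expand again around a new point. Each round brings us a constant factor closer to the real line and loses a constant fraction of the correct digits. Two randomized Newton steps restore these digits. They are affordable for a reason that also drives the lower bounds in \cite{AOSS18}: a closed walk in a tree must retrace every edge that it uses. The Newton correction is a sum over paths traversed out and back, so its terms are dominated by squared amplitudes and can be sampled.

\paragraph{A Quasi-Polynomial Simulation.}
Theorem~\ref{thm:positive} samples the output of the walk within total variation distance $\eps$ in time $n^{O(\log n)}$, where $n$ bounds $t$, $1/\eps$ and the degree. The weights are arbitrary, and each vertex may carry a coin of dimension up to $n$. The theorem also covers discrete-time walks that use a different unitary in every step. So the answer to Problem~\ref{prob:main} is no.

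\paragraph{A Matching Lower Bound.}
Theorem~\ref{thm:negative} gives walks in the same model that need $n^{\Omega(\log n)}$ classical queries. This is the easier direction. It combines the recursion of Bernstein and Vazirani \cite{BV97} with known query lower bounds.

\subsection{Motivation and Applications}

Quantum walks gain their exponential speedups by forgetting the route that they took. Childs, Coudron and Gilani \cite{CCG23} made this precise for welded trees and a class of algorithms that remember a path to the entrance. A walk on a tree always remembers such a path, and our theorem limits its power for every input. The same limit holds on any graph whose girth is large compared with the duration of the walk (Corollary~\ref{cor:girth}).

\paragraph{Matchings with Complex Activities.}
For a graph $\cG$ with $n$ vertices and maximum degree $\Delta$, let $Z_\cG(\gamma)=\sum_M\gamma^{|M|}$, where $M$ ranges over matchings. For $\gamma>0$, Jerrum and Sinclair \cite{JS89} approximate $Z_\cG(\gamma)$ in polynomial time on all graphs. For rational $\gamma<0$, approximation is \#P-hard \cite{BGGS21}. For non-real $\gamma$ there is no distribution to sample, and the known methods are interpolation and correlation decay \cite{Bar16,PR17,BGGS21}. Their worst-case exponents grow at least like $\sqrt\Delta$, so on general graphs they take time $2^{n^{\Omega(1)}}$. In Section~\ref{sec:apps} we obtain time $(n/\eps)^{O(\log\Delta)}$ for every fixed non-real $\gamma$.

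\paragraph{Roots of the Matching Polynomial.}
Enumerating the top coefficients gives the largest root within a factor $1+\eps$ in time $n^{O(\log n/\sqrt\eps)}$ \cite{AOSS18}. We find every root within $\eps$ in time $(n/\eps)^{O(\log(n/\eps))}$.

\paragraph{Discussion.}
Several of our tools are standard. The recursion for the resolvent is that of \cite{AAT73}, and extrapolation from logarithmically many coefficients also underlies Barvinok's method \cite{Bar16}. Our branching process is a relative of \cite{Knu75,AV94}. Estimating inner products and sampling linear combinations by squared amplitudes follows \cite{VdN11,Tan19}. What is new is that approximate resolvents on a tree can be corrected at polynomial cost, so that extrapolation can be repeated.

The lower bound uses large coins and degrees. We do not determine the best exponent for bounded-degree trees without a coin, and we do not know whether the algorithms for matchings can be made polynomial.

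\section{Preliminaries}

We write $\norm\cdot$ for the Euclidean norm and the operator norm. Trees are finite, but their size never enters a bound. Each vertex has at most $d$ children, where $d\ge2$, and $\cT_v$ is the subtree rooted at $v$. A sum $\sum_{u\leftarrow v}$ runs over the children $u$ of $v$. Oracle calls, arithmetic operations and biased coin flips have unit cost. The facts in this section are proved in Appendix~\ref{app}.

\paragraph{Local Operators.}
Each vertex carries a copy of $\C^b$, called its coin, so a vector $x$ has a component $x(v)\in\C^b$ at each vertex. \emph{Measuring} $x\neq0$ gives the pair $(v,a)$ with probability $|x(v)_a|^2/\norm x^2$.

\begin{definition}
An operator is \emph{local} if its $(v,w)$ block vanishes unless $v$ and $w$ are equal or adjacent. Given $v$, the oracle returns the children $u$ of $v$ and the blocks $(v,v)$, $(u,v)$ and $(v,u)$.
\end{definition}

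Throughout, $H$ is local and Hermitian, with $\norm H\le1$. Let $A_v$ be its $(v,v)$ block, and let $B_u$ be its $(u,v)$ block, where $v$ is the parent of $u$. Applying $H$ to vectors supported at $v$ shows that $\sum_{u\leftarrow v}B_u^*B_u\preceq I$. Hence, for any matrices $X_u$,
\begin{equation}\label{eq:contract}
\Big\lVert\sum_{u\leftarrow v}B_u^*X_uB_u\Big\rVert\le\max_u\norm{X_u}.
\end{equation}
Let $H_v$ be the principal submatrix of $H$ on $\cT_v$, and let $G_v(z)$ be the $(v,v)$ block of $(z-H_v)^{-1}$. The poles of $G_v$ are real, and
\[ \norm{G_v(z)}\le1/|\im z|,\qquad G_v(\bar z)=G_v(z)^*. \]

\paragraph{Balanced Weights.}

\begin{definition}
A weight $m\ge0$ on $\cT_v$ is \emph{$M$-balanced} if $m(v)>0$ and $\sum_{w\in\cT_u}m(w)\le M\,m(u)$ for all $u\in\cT_v$.
\end{definition}

Positive combinations of $M$-balanced weights are $M$-balanced. Such weights arise from resolvents, even after a small perturbation that need not be Hermitian.

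\begin{fact}\label{fact:schur}
Let $0<\eta\le1$ and $|\im z|\ge\eta$. Let $E$ be block diagonal, with blocks $E_v$ of norm at most $\eta/2$. Then $\tR_v=(z-H_v+E)^{-1}$ exists on $\cT_v$ and has norm at most $2/\eta$. Its $(v,v)$ block $\Gamma_v$ is invertible, and
\begin{equation}\label{eq:schur}
\Gamma_v^{-1}=z-A_v+E_v-\sum_{u\leftarrow v}B_u^*\Gamma_uB_u.
\end{equation}
If $\xi\ne0$ is supported at $v$, then $x=\tR_v\xi$ satisfies
\begin{equation}\label{eq:path}
x(v)=\Gamma_v\xi,\qquad x(u)=\Gamma_uB_u\,x(w)\quad\text{for each $w\in\cT_v$ and each child $u$ of $w$},
\end{equation}
and the weight $\norm{x(w)}^2$ is $(5/\eta^2)$-balanced.
\end{fact}

The \emph{branching process} of $m$ starts with one particle at $v$. Independently for each child $u$ of $w$, a particle at $w$ places $\lfloor r\rfloor$ or $\lceil r\rceil$ particles at $u$, with mean $r=m(u)/m(w)$. Running the process requires $m$ only at occupied vertices and their children.

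\begin{fact}\label{fact:branch}
Let $m$ be $M$-balanced. Let $N_w$ be the number of particles placed at $w$, and let $S=\sum_wN_w$. Then $\E N_w=m(w)/m(v)$, $\E S\le M$ and $\E S^2\le2M^3$.
\end{fact}

\paragraph{Chebyshev Polynomials.}
Let $T_J$ be the polynomial with $T_J(\cos\phi)=\cos J\phi$. Dividing by $1+i\theta T_J$ turns a bounded polynomial into a short sum of resolvents.

\begin{fact}\label{fact:poles}
Let $p$ have degree at most $k$, where $k\geq1$, and let $|p|\le1$ on $[-1,1]$. For $0<\theta<1/2$ one can compute $J=O(k\log(1/\theta))$, with $J\ge2$, and numbers $z_j,c_j$ such that $|z_j|<2$, $|\im z_j|\ge1/J^2$, $|c_j|\le5/J$ and
\[ \Big|p(\lambda)-\sum_{j=1}^J\frac{c_j}{z_j-\lambda}\Big|\le\theta\qquad\text{for all }\lambda\in[-1,1]. \]
\end{fact}

\paragraph{Estimators and Tables.}

\begin{definition}
A \emph{$\delta$-estimator at $z$} is a randomized procedure that, given any vertex $v$, returns a matrix within $\delta$ of $G_v(z)$ with probability at least $9/10$. A \emph{$\tau$-table at $z$} is a fixed family $(\tG_v)_{v\in\cT}$ with $\norm{\tG_v-G_v(z)}\le\tau$ for every $v$.
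\end{definition}

An estimator may fail at some vertices, while a table is accurate at all of them. The next fact lets us reason about tables only.

\begin{fact}\label{fact:table}
Suppose that an algorithm always reads at most $Q$ entries from one or more tables. For $0<\beta<1/2$, its reads can be answered by $O(Q\log(Q/\beta))$ calls to $\delta$-estimators, so that its output is within total variation distance $\beta$ of a mixture of its outputs on $2b\delta$-tables.
\end{fact}

\paragraph{Query Complexity.}
Let $R(f)$ be the randomized query complexity of a partial Boolean function $f$, with error $1/3$.

\begin{theorem}[\cite{GLSS19}]\label{thm:compose}
There is a constant $c>0$ such that $R(f\circ g)\ge c\,R(f)\sqrt{R(g)}$ for all partial Boolean functions $f$ and $g$.
\end{theorem}

Let $N$ be a power of $4$, and let $W$ be the unitary $N\times N$ Hadamard transform. For $x,y\in\{\pm1\}^N$, with diagonal matrices $D_x,D_y$, put $\Phi(x,y)=\bra0WD_yWD_xW\ket0$. We regard $\Phi$ as a partial Boolean function, defined where its value is $\pm1$.

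\begin{fact}[Girish and Servedio \cite{GS25}]\label{fact:forr}
$R(\Phi)\ge N^{1/4-o(1)}$.
\end{fact}

\section{Simulation of Quantum Walks}

A \emph{walk of duration $t$} starts from a given unit vector $\xi$ supported at the root. Its final state is $e^{-itH}\xi$ in continuous time, and $U_t\cdots U_1\xi$ in discrete time, where the $U_s$ are local unitaries. The following two theorems answer Problem~\ref{prob:main}.

\begin{theorem}\label{thm:positive}
Let $0<\eps<1/2$ and $b,d,t,1/\eps\le n$. There is a classical randomized algorithm that runs in time $n^{O(\log n)}$ and samples, within total variation distance $\eps$, a measurement of the final state of any walk of duration $t$ on a tree.
\end{theorem}

For instance, suppose that a walk of polynomial duration reaches level $n$ of a binary decision tree with inverse polynomial probability. Then repeated classical sampling finds a node on that level in time $n^{O(\log n)}$.

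\begin{theorem}\label{thm:negative}
For infinitely many $n$ there is a family of discrete-time walks on a tree, with $b,d,t\le n$, for which sampling within total variation distance $1/3$ requires $n^{\Omega(\log n)}$ classical oracle calls.
\end{theorem}

Most of the work goes into the next statement, from which we derive Theorem~\ref{thm:positive} and the applications.

\begin{theorem}\label{thm:resolvent}
Let $0<\eta,\eps\le1/2$. For every $z$ with $|\im z|\ge\eta$ there is an $\eps$-estimator at $z$ that runs in time $(bd/(\eta\eps))^{O(\log(d/\eta))}$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:resolvent}: An Algorithm for the Resolvent}

By taking adjoints we may assume that $\im z\ge\eta$. Let $L=\lceil100\,bd/(\eta\eps)\rceil$. Algorithm~\ref{alg} builds an $L^{-100}$-estimator at $z$ from estimators of the same accuracy that are farther from the real line.

\begin{algorithm}
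\caption{An $L^{-100}$-estimator at $z$}\label{alg}
\begin{algorithmic}
\If{$|z|\ge2$}
\State Sum the top $O(\log L)$ terms of the expansion of $G_v$ at infinity (Claim~\ref{claim:far}).
\Else
\State Use this algorithm at $O(\log L)$ points with imaginary part at least $\frac32\im z$.
\State Extrapolate from these points to get an $L^{-32}$-estimator at $z$ (Claim~\ref{claim:extrapolate}).
\State Correct it to an $L^{-57}$-estimator at $z$ (Claim~\ref{claim:correct}).
\State Correct it again to an $L^{-107}$-estimator at $z$, and run this on the input vertex.
\EndIf
\end{algorithmic}
\end{algorithm}

Far from the roots, the top coefficients can be computed exactly.

\begin{claim}\label{claim:far}
If $|z|\ge2$, then $G_v(z)$ can be computed within $L^{-100}$ in time $L^{O(\log d)}$.
\end{claim}
\begin{proof}
We have $G_v(z)=\sum_{\ell\ge0}z^{-\ell-1}(H_v^\ell)_{vv}$, and the terms with $\ell\ge k$ contribute at most $2^{-k}$. Take $k=\lceil100\log_2L\rceil$. The remaining terms depend only on the $O(d^k)$ vertices of $\cT_v$ within distance $k$ of $v$.
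\end{proof}

Closer to the roots, we recover the top coefficients of a local expansion from noisy values.

\begin{claim}\label{claim:extrapolate}
Let $y=\im z\ge\eta$. There is an $L^{-32}$-estimator at $z$ that uses $L^{O(1)}$ operations and calls to $L^{-100}$-estimators at points with imaginary part at least $3y/2$.
\end{claim}
\begin{proof}
Let $F(\zeta)=G_v(z+iy+y\zeta)=\sum_\ell C_\ell\zeta^\ell$, so that $G_v(z)=F(-i)$. Since the poles of $G_v$ are real, $F$ is analytic with norm at most $2/y$ on $|\zeta|\le3/2$. Cauchy's estimate gives $\norm{C_\ell}\le(2/y)(2/3)^\ell$.

Let $k=\lceil66\log_2L\rceil$ and $\omega=e^{2\pi i/k}$. For $0\le\ell<k$ put
\[ \widehat C_\ell=\frac{2^\ell}k\sum_{j=0}^{k-1}\omega^{-j\ell}F(\omega^j/2)=\sum_{r\ge0}2^{-rk}C_{\ell+rk}. \]
Using $2/3<2^{-1/2}$, we get
\[ \Big\lVert\sum_{\ell<k}\widehat C_\ell(-i)^\ell-F(-i)\Big\rVert\le2\sum_{\ell\ge k}\norm{C_\ell}\le\frac{12}y\Big(\frac23\Big)^k\le\frac{12}\eta L^{-33}. \]
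The matrices $F(\omega^j/2)$ are values of $G_v$ at points with imaginary part at least $3y/2$. By Fact~\ref{fact:table}, with probability $9/10$ we obtain all of them within $2bL^{-100}\le L^{-99}$. These errors change the sum by at most $2^kL^{-99}\le2L^{-33}$. Finally, $2+12/\eta\le L$.
\end{proof}

To regain the lost accuracy, we first observe that an approximate table is the exact table of a nearby operator. This is why errors do not accumulate with the depth of the tree.

\begin{claim}\label{claim:backward}
Let $|z|\le2$ and $|\im z|\ge\eta$. Let $\tG$ be a $\tau$-table at $z$, with $\tau\le\eta^3/66$. Then each $\tG_v$ is invertible, and the residuals
\[ E_v=\tG_v^{-1}-\Big(z-A_v-\sum_{u\leftarrow v}B_u^*\tG_uB_u\Big) \]
satisfy $\norm{E_v}\le33\tau/\eta^2\le\eta/2$. For this $E$, the matrices of Fact~\ref{fact:schur} are $\Gamma_v=\tG_v$.
\end{claim}
\begin{proof}
By \eqref{eq:contract} and the case $E=0$ of \eqref{eq:schur}, we have $\norm{G_v^{-1}}\le3+1/\eta\le4/\eta$. Since $4\tau/\eta\le1/2$, the matrix $\tG_v$ is invertible and $\norm{\tG_v^{-1}}\le8/\eta$. Hence $\norm{\tG_v^{-1}-G_v^{-1}}\le32\tau/\eta^2$. The same case of \eqref{eq:schur} gives
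\[ E_v=(\tG_v^{-1}-G_v^{-1})+\sum_{u\leftarrow v}B_u^*(\tG_u-G_u)B_u, \]
and the last sum has norm at most $\tau$. This proves the bound on $E_v$. Both $\Gamma$ and $\tG$ satisfy \eqref{eq:schur}, so they agree by induction from the leaves.
\end{proof}

\begin{claim}\label{claim:correct}
Let $|z|\le2$, $\im z\ge\eta$ and $\delta\le L^{-3}$. There is an $L^7\delta^2$-estimator at $z$ that uses $\poly(1/\delta)$ operations and calls to a $\delta$-estimator at $z$.
\end{claim}
\begin{proof}
Fix the input vertex $v$, and suppose first that we have a $2b\delta$-table $\tG$. Claim~\ref{claim:backward} applies and gives $\norm E\le66b\delta/\eta^2\le L^2\delta$. On $\cT_v$, let $R=(z-H_v)^{-1}$ and $\tR=(z-H_v+E)^{-1}$. Two uses of the resolvent identity give
\[ R=\tR+\tR E\tR+\tR ERE\tR. \]
Taking $(v,v)$ blocks,
\begin{equation}\label{eq:newton}
\norm{G_v-\tG_v-(\tR E\tR)_{vv}}\le4\eta^{-3}L^4\delta^2\le L^7\delta^2/2.
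\end{equation}
It therefore suffices to estimate each entry of $(\tR E\tR)_{vv}$ within $\delta^2/b$.

For the entry $(a,a')$, let $x=\tR\ket{v,a'}$ and $y=\tR^*\ket{v,a}$. Define
\[ f(w)=\langle y(w),E_wx(w)\rangle,\qquad m(w)=\norm{x(w)}^2+\norm{y(w)}^2. \]
The entry equals $\sum_wf(w)$, and $|f(w)|\le m(w)$. Apply Fact~\ref{fact:schur} to $(z,E)$ for $x$, and to $(\bar z,E^*)$ for $y$. The matrices $\Gamma_w$ in these two cases are $\tG_w$ and $\tG_w^*$. So \eqref{eq:path} computes $x$ and $y$ at a child from their values at its parent and one table entry. Moreover, $m$ is $M$-balanced with $M=5/\eta^2$, and $m(v)\le8/\eta^2$.

Run the branching process of $m$, and let
\[ X=m(v)\sum_{w:\,N_w>0}N_w\frac{f(w)}{m(w)}. \]
Each particle costs $O(d)$ table reads and $\poly(b,d)$ operations. By Fact~\ref{fact:branch},
\[ \E X=\sum_wf(w),\qquad \E|X|^2\le m(v)^2\,\E S^2\le L^{O(1)}. \]
By Chebyshev's inequality, the mean of $L^{O(1)}\delta^{-4}$ independent copies is within $\delta^2/b$ of the entry, except with probability $1/(30b^2)$.

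The expected number of particles is at most $M$ per copy. We abort if the total over all entries and copies exceeds $30M$ times the number of copies, which has probability at most $1/30$. We also abort if a table entry is singular. The cost is now $\poly(1/\delta)$ whatever values are read. Finally, use Fact~\ref{fact:table} with $\beta=1/30$ to replace the table by the $\delta$-estimator. The three failure probabilities add up to $1/10$.
\end{proof}

These claims justify every line of Algorithm~\ref{alg}. Each level of the recursion makes $L^{O(1)}$ calls to the next, and multiplies the imaginary part by at least $3/2$. So every branch reaches Claim~\ref{claim:far} within $\lceil\log_{3/2}(2/\eta)\rceil$ levels. The total time is $L^{O(\log(1/\eta))}\cdot L^{O(\log d)}$. Since $L^{-100}\le\eps$, Theorem~\ref{thm:resolvent} follows.

\subsection{Proof of Theorem \ref{thm:positive}: Sampling the Walk}

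We first treat an arbitrary bounded polynomial of $H$.

\begin{lemma}\label{lem:sample}
Let $p$ have degree at most $k$, with $|p|\le1$ on $[-1,1]$, and suppose that $\psi=p(H)\xi$ has norm at least $1/2$. If $0<\eps<1/2$ and $b,d,k,1/\eps\le n$, then a measurement of $\psi$ can be sampled within total variation distance $\eps$ in time $n^{O(\log n)}$.
\end{lemma}
\begin{proof}
Apply Fact~\ref{fact:poles} with $\theta=\eps/27$, and put $\eta=1/J^2$ and $\tau=\theta\eta^4/66$. Suppose first that we have a $\tau$-table at each $z_j$, with residual $E^{(j)}$. Define
\[ x_j=(z_j-H+E^{(j)})^{-1}\xi,\qquad\widetilde\psi=\sum_jc_jx_j. \]
By Claim~\ref{claim:backward} and the resolvent identity, $\norm{x_j-(z_j-H)^{-1}\xi}\le66\tau/\eta^4=\theta$. Hence $\norm{\widetilde\psi-\psi}\le6\theta$ and $\norm{\widetilde\psi}\ge1/4$. The two vectors are within $24\theta$ after normalization, so their measurements are within total variation distance $24\theta$.

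Let $m(w)=(25/J)\sum_j\norm{x_j(w)}^2$. This weight is $M$-balanced with $M=5/\eta^2$, and $m(o)\le100/\eta^2$. By Cauchy--Schwarz, $\norm{\widetilde\psi(w)}^2\le m(w)$. Both $m$ and $\widetilde\psi$ can be computed along paths by \eqref{eq:path}.

Put $\Lambda=\lceil3200M^3/(\theta\eta^2)\rceil$ and perform the following trial. Run the branching process of $m$, and reject as soon as it has more than $\Lambda$ particles. Choose $r$ uniformly from $\{1,\dots,\Lambda\}$, and reject if $r>S$. Otherwise let $w$ be the location of the $r$-th particle. Output $(w,a)$ with probability $|\widetilde\psi(w)_a|^2/m(w)$, and reject with the remaining probability.

The trial outputs $(w,a)$ with probability
\[ \frac{\E[N_w\mathbf 1_{S\le\Lambda}]}{\Lambda}\cdot\frac{|\widetilde\psi(w)_a|^2}{m(w)}\ \le\ \frac{|\widetilde\psi(w)_a|^2}{\Lambda\,m(o)}. \]
Summed over $(w,a)$, the right side is at least $\eta^2/(1600\Lambda)$. The sum of the differences between the two sides is at most
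\[ \E[S\mathbf 1_{S>\Lambda}]/\Lambda\le2M^3/\Lambda^2\le\theta\eta^2/(1600\Lambda). \]
So a trial succeeds with probability $n^{-O(1)}$. Conditioned on success, its output is within distance $\theta$ of a measurement of $\widetilde\psi$. We return the first success among $n^{O(1)}$ trials, which exists with probability at least $1-\theta$.

This procedure reads $n^{O(1)}$ table entries. We supply them by Theorem~\ref{thm:resolvent}, with accuracy $\tau/(2b)$, and Fact~\ref{fact:table}, with $\beta=\theta$. The total error is at most $27\theta=\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
For continuous time, let $\theta=\eps/4$, and let $q$ be the Taylor polynomial of $e^{-it\lambda}$ of degree $k=\lceil e^2t+\ln(1/\theta)\rceil$. Its error on $[-1,1]$ is at most $t^{k+1}/(k+1)!\le\theta$. Then $p=q/(1+\theta)$ satisfies the hypotheses of Lemma~\ref{lem:sample}, and the measurements of $p(H)\xi$ and $e^{-itH}\xi$ are within distance $2\theta$. Apply the lemma with error $\eps/2$.

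For discrete time, we add the clock of Feynman and Peres \cite{Per85} to the coin. Let
\[ H=\sum_{s=1}^t\frac{\sqrt{s(t+1-s)}}t\Big(U_s\otimes\ket s\bra{s-1}+U_s^*\otimes\ket{s-1}\bra s\Big). \]
This operator is local on the same tree, with coin dimension $b(t+1)$. If $V=\sum_{s=0}^tU_s\cdots U_1\otimes\ket s\bra s$, then $V^*HV=I\otimes Y$. Here $Y$ is the average of the $t$ Pauli $X$ operators on the symmetric subspace of $t$ qubits, and $\ket s$ is the symmetric state of Hamming weight $s$. Hence $\norm H=1$, and
\[ e^{-i(\pi t/2)H}(\xi\otimes\ket0)=(-i)^t\,U_t\cdots U_1\xi\otimes\ket t. \]
The continuous-time case now applies, with all parameters $n^{O(1)}$.
\end{proof}

\begin{corollary}\label{cor:girth}
There is a constant $C$ such that Theorem~\ref{thm:positive} also holds on graphs of maximum degree $d$ and girth at least $C(t+\log(1/\eps))$.
\end{corollary}
\begin{proof}
The preceding proof reduces either kind of walk to $p(H)\xi$, where $p$ has degree $k=O(t+\log(1/\eps))$. This vector is unchanged if we restrict $H$ to the ball of radius $k$ around the starting vertex. That ball induces a tree when the girth exceeds $2k+1$.
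\end{proof}

\subsection{Proof of Theorem \ref{thm:negative}: A Matching Lower Bound}

Let $N$ be a large power of $4$, and let $h=\log_2N$. Take the complete tree of height $h$ in which every internal vertex $v$ has $2N$ children $v_{1,a},v_{2,a}$, for $0\le a<N$. Each leaf has an unknown value in $\{\pm1\}$. The value of an internal vertex is $\Phi(x,y)$, where $x$ and $y$ list the values of its two groups of children. We are promised that all values are $\pm1$.

Let $f_h$ be the value of the root as a function of the leaves. Since $f_h=f_{h-1}\circ\Phi$, Theorem~\ref{thm:compose} and Fact~\ref{fact:forr} give
\begin{equation}\label{eq:lower}
R(f_h)\ge\big(cN^{1/8-o(1)}\big)^h=N^{\Omega(\log N)}.
\end{equation}

We now compute $f_h$ exactly by a walk with coin states $0,\dots,N-1$ and $*$. All operators below act as the identity on basis states that are not mentioned. Let $V_0$ multiply $\ket{v,0}$ by the value of $v$ at every leaf. At every vertex $v$ of height $\ell\ge1$, let $W_\ell$ apply $W$ to the first $N$ coin states, and let $S_{\ell,j}$ exchange $\ket{v,a}$ with $\ket{v_{j,a},0}$ for all $a$. These are local unitaries. Define
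\[ V_\ell=W_\ell\,(S_{\ell,2}V_{\ell-1}S_{\ell,2})\,W_\ell\,(S_{\ell,1}V_{\ell-1}S_{\ell,1})\,W_\ell. \]
This is a product of $8\cdot2^\ell-7$ local unitaries.

We claim that $V_\ell$ multiplies $\ket{v,0}$ by the value of $v$ whenever $v$ has height $\ell$. By induction, the two bracketed products act on the first $N$ coin states at $v$ as $D_y$ and $D_x$. So the coin state $\ket0$ is sent to $WD_yWD_xW\ket0$. This unit vector has inner product $\Phi(x,y)=\pm1$ with $\ket0$, and hence equals $\Phi(x,y)\ket0$.

Start at $\ket{o,0}$, and apply a $2\times2$ Hadamard matrix to $\ket{o,0},\ket{o,*}$ before and after $V_h$. The measurement gives $(o,0)$ if $f_h=1$, and $(o,*)$ if $f_h=-1$. The walk has $b,d,t\le n:=8N$, and each oracle call reveals at most one leaf value. A sampler with error $1/3$ thus computes $f_h$ with error $1/3$, and \eqref{eq:lower} completes the proof.

\section{Applications to Matching Polynomials}\label{sec:apps}

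Let $\cG$ be a graph on $\{1,\dots,n\}$ with degrees at most $\Delta$, where $2\le\Delta\le n$. Its matching polynomial is
\[ \mu_\cG(x)=\sum_M(-1)^{|M|}x^{n-2|M|}=x^nZ_\cG(-1/x^2). \]
Its roots $\lambda_1\ge\dots\ge\lambda_n$ are real and lie in $[-\Delta,\Delta]$ \cite{HL72}. The \emph{path tree} of $(\cG,v)$ has a vertex for each self-avoiding path that starts at $v$. The children of a path are its extensions by one edge.

\begin{theorem}[Godsil \cite{God81}]\label{thm:godsil}
If $A$ is the adjacency matrix of the path tree of $(\cG,v)$, then
\[ \mu_{\cG-v}(x)/\mu_\cG(x)=\bra o(x-A)^{-1}\ket o. \]
\end{theorem}

We use Theorem~\ref{thm:resolvent} with $H=A/\Delta$, $b=1$ and $d=\Delta$. The oracle is computable in polynomial time, and the ratio above equals $G_o(x/\Delta)/\Delta$.

\subsection{Evaluation at Complex Activities}

\begin{theorem}\label{thm:evaluate}
Fix $\gamma\in\C\setminus(-\infty,0]$. There is a randomized algorithm that, given $\cG$ and $0<\eps<1/2$, runs in time $(n/\eps)^{O_\gamma(\log\Delta)}$ and with probability at least $2/3$ returns $\widehat Z$ such that $|\widehat Z-Z_\cG(\gamma)|\le\eps|Z_\cG(\gamma)|$.
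\end{theorem}
\begin{proof}
Choose $x$ with $x^2=-1/\gamma$. Then $x$ is not real. Let $\cG_v$ be the subgraph induced on $\{v,\dots,n\}$, and let $g_v=\mu_{\cG_v-v}(x)/\mu_{\cG_v}(x)$. By telescoping,
\[ Z_\cG(\gamma)=\prod_{v=1}^n\frac1{xg_v}. \]
It suffices to find each $g_v$ with relative error $\eps/(4n)$. The recursion \eqref{eq:schur} gives $|1/g_v|\le|x|+\Delta/|\im x|$. So additive error $c_\gamma\eps/(n\Delta)$ is enough, for some $c_\gamma>0$. Apply Theorem~\ref{thm:resolvent} to each of the $n$ path trees with $\eta=\min\{1/2,|\im x|/\Delta\}$, and take medians so that each estimate fails with probability at most $1/(3n)$.
\end{proof}

\subsection{Computation of All Roots}

The algorithm of \cite{AOSS18} tests a threshold by summing a polynomial over the roots. With coefficients found by enumeration, its cost is exponential in the degree of that polynomial. We can now estimate such sums at a cost that is quasi-polynomial in the degree.

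\begin{theorem}\label{thm:roots}
There is a randomized algorithm that, given $\cG$ and $0<\eps<1/2$, runs in time $(n/\eps)^{O(\log(n/\eps))}$ and with probability at least $2/3$ returns all of $\lambda_1,\dots,\lambda_n$ within additive error $\eps$.
\end{theorem}
\begin{proof}
Let $G^{(v)}$ be the function $G_o$ for the path tree of $(\cG,v)$. Differentiating the definition of $\mu_\cG$ gives $\mu_\cG'=\sum_v\mu_{\cG-v}$. Hence, by Theorem~\ref{thm:godsil},
\begin{equation}\label{eq:trace}
\sum_{i=1}^n\frac1{z-\lambda_i/\Delta}=\sum_{v=1}^nG^{(v)}(z).
\end{equation}

Let $a$ range over the multiples of $\eps$ in $[-\Delta-2\eps,\Delta+2\eps]$. Let $\varphi_a$ equal $0$ below $a$, equal $1$ above $a+\eps$, and be linear in between. On $[-1,1]$, a Bernstein polynomial $p_a$ of degree $\poly(n/\eps)$ takes values in $[0,1]$ and approximates $\lambda\mapsto\varphi_a(\Delta\lambda)$ within $1/(12n)$. Apply Fact~\ref{fact:poles} to $p_a$ with $\theta=1/(12n)$, and estimate every $G^{(v)}(z_j)$ within $1/(60n)$. By Theorem~\ref{thm:resolvent} and medians, all these estimates succeed with probability $2/3$ within the stated time. Through \eqref{eq:trace} they give numbers $s_a$ with
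\[ \Big|s_a-\sum_i\varphi_a(\lambda_i)\Big|\le\frac14. \]

For $1\le r\le n$, take the largest grid point $a$ with $s_a\ge r-1/2$. It exists and is not the last grid point, since $\sum_i\varphi_a(\lambda_i)$ is $n$ at the first point and $0$ at the last. Then $\sum_i\varphi_a(\lambda_i)>r-1$, so $\lambda_r>a$. Also $\sum_i\varphi_{a+\eps}(\lambda_i)<r$, so $\lambda_r<a+2\eps$. We return $a+\eps$.
\end{proof}

\begin{thebibliography}{AOSS18}\small
\bibitem[AAT73]{AAT73} R. Abou-Chacra, P. W. Anderson and D. J. Thouless. A selfconsistent theory of localization. \emph{J. Phys. C} 6, 1973.
\bibitem[AOSS18]{AOSS18} N. Anari, S. Oveis Gharan, A. Saberi and N. Srivastava. Approximating the largest root and applications to interlacing families. \emph{SODA}, 2018.
\bibitem[AV94]{AV94} D. Aldous and U. Vazirani. ``Go with the winners'' algorithms. \emph{FOCS}, 1994.
\bibitem[Bar16]{Bar16} A. Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.
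\bibitem[BGG\v S21]{BGGS21} I. Bez\'akov\'a, A. Galanis, L. A. Goldberg and D. \v Stefankovi\v c. The complexity of approximating the matching polynomial in the complex plane. \emph{ACM Trans. Comput. Theory} 13, 2021.
\bibitem[BV97]{BV97} E. Bernstein and U. Vazirani. Quantum complexity theory. \emph{SIAM J. Comput.} 26, 1997.
\bibitem[CCD+03]{CCD03} A. Childs, R. Cleve, E. Deotto, E. Farhi, S. Gutmann and D. Spielman. Exponential algorithmic speedup by a quantum walk. \emph{STOC}, 2003.
\bibitem[CCG23]{CCG23} A. Childs, M. Coudron and A. S. Gilani. Quantum algorithms and the power of forgetting. \emph{ITCS}, 2023.
\bibitem[FG98]{FG98} E. Farhi and S. Gutmann. Quantum computation and decision trees. \emph{Phys. Rev. A} 58, 1998.
\bibitem[FGG08]{FGG08} E. Farhi, J. Goldstone and S. Gutmann. A quantum algorithm for the Hamiltonian NAND tree. \emph{Theory of Computing} 4, 2008.
\bibitem[GLSS19]{GLSS19} D. Gavinsky, T. Lee, M. Santha and S. Sanyal. A composition theorem for randomized query complexity via max-conflict complexity. \emph{ICALP}, 2019.
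\bibitem[God81]{God81} C. D. Godsil. Matchings and walks in graphs. \emph{J. Graph Theory} 5, 1981.
\bibitem[GS25]{GS25} U. Girish and R. Servedio. Forrelation is extremally hard. Preprint, 2025.
\bibitem[HL72]{HL72} O. Heilmann and E. Lieb. Theory of monomer-dimer systems. \emph{Comm. Math. Phys.} 25, 1972.
\bibitem[JS89]{JS89} M. Jerrum and A. Sinclair. Approximating the permanent. \emph{SIAM J. Comput.} 18, 1989.
\bibitem[Knu75]{Knu75} D. Knuth. Estimating the efficiency of backtrack programs. \emph{Math. Comp.} 29, 1975.
\bibitem[Mon18]{Mon18} A. Montanaro. Quantum-walk speedup of backtracking algorithms. \emph{Theory of Computing} 14, 2018.
\bibitem[MS24]{MS24} A. Montanaro and C. Shao. Quantum and classical query complexities of functions of matrices. \emph{STOC}, 2024.
\bibitem[Per85]{Per85} A. Peres. Reversible logic and quantum computers. \emph{Phys. Rev. A} 32, 1985.
\bibitem[PR17]{PR17} V. Patel and G. Regts. Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. \emph{SIAM J. Comput.} 46, 2017.
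\bibitem[Tan19]{Tan19} E. Tang. A quantum-inspired classical algorithm for recommendation systems. \emph{STOC}, 2019.
\bibitem[VdN11]{VdN11} M. Van den Nest. Simulating quantum computers with probabilistic methods. \emph{Quantum Inf. Comput.} 11, 2011.
\bibitem[ZKH12]{ZKH12} B. Zhan, S. Kimmel and A. Hassidim. Super-polynomial quantum speed-ups for Boolean evaluation trees with hidden structure. \emph{ITCS}, 2012.
\end{thebibliography}

\appendix
\section{Proofs of Preliminary Facts}\label{app}

\begin{proof}[Proof of Fact \ref{fact:schur}]
Every singular value of $z-H_v$ is at least $\eta$, so $\norm{\tR_v}\le2/\eta$. Let $u$ be a child of $w\in\cT_v$. The only edge that leaves $\cT_u$ is $uw$. Hence the rows of $(z-H_v+E)x=\xi$ indexed by $\cT_u$ say that
\[ x|_{\cT_u}=\tR_u\,B_ux(w), \]
where $B_ux(w)$ is regarded as a vector supported at $u$. The component at $u$ gives \eqref{eq:path}. Substituting it into the row indexed by $v$ gives \eqref{eq:schur}. Taking norms instead gives
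\[ \sum_{u\leftarrow w}\norm{x|_{\cT_u}}^2\le\frac4{\eta^2}\sum_{u\leftarrow w}\norm{B_ux(w)}^2\le\frac4{\eta^2}\norm{x(w)}^2. \]
Since $x(v)\ne0$ and $1+4/\eta^2\le5/\eta^2$, the weight is balanced as claimed.
\end{proof}

\begin{proof}[Proof of Fact \ref{fact:branch}]
If $m(u)=0$, then $m$ vanishes on $\cT_u$, and we may discard that subtree. The offspring means telescope along a path, which gives $\E N_w=m(w)/m(v)$. In the same way, the progeny of one particle at any vertex, counting the particle itself, has mean at most $M$. Let $V_w$ be the variance of this progeny for a particle at $w$. An offspring number with mean $r$ has variance at most $r$, so
\[ V_w\le\sum_{u\leftarrow w}\frac{m(u)}{m(w)}\,(V_u+M^2). \]
Unrolling gives $V_v\le M^2\sum_{w\ne v}m(w)/m(v)\le M^3$. Thus $\E S^2\le M^3+M^2\le2M^3$.
\end{proof}

\begin{proof}[Proof of Fact \ref{fact:poles}]
Let $\sinh\sigma=1/\theta$, so that $\sigma>1$, and let $J=\lceil k\sigma\rceil>k$. On $[-1,1]$ the value $T_J$ is real and $|T_J|\le1$. So $p/(1+i\theta T_J)$ is within $\theta$ of $p$ there. The denominator has the $J$ distinct roots
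\[ z_j=\cos\phi_j,\qquad\phi_j=\frac{\pi/2+2\pi j-i\sigma}J, \]
because $T_J(z_j)=i\sinh\sigma=i/\theta$. Partial fractions give the required sum, with $c_j=-p(z_j)/(i\theta T_J'(z_j))$.

The real part of $\phi_j$ is an odd multiple of $\pi/(2J)$. Hence $|\im z_j|\ge\sin(\pi/(2J))\sinh(\sigma/J)\ge1/J^2$. Since $\sigma/J\le1$, both $|z_j|$ and $|\sin\phi_j|$ are at most $\cosh1<2$. It follows that
\[ |T_J'(z_j)|=\frac{J\cosh\sigma}{|\sin\phi_j|}\ge\frac J{\theta\cosh1}. \]
The maximum principle, applied to the polynomial $\zeta^kp((\zeta+1/\zeta)/2)$ on the unit disc, gives $|p(z_j)|\le e^{k\sigma/J}\le e$. So $|c_j|\le(e\cosh1)/J\le5/J$.
\end{proof}

\begin{proof}[Proof of Fact \ref{fact:table}]
When an entry is first read, call the estimator $O(\log(Q/\beta))$ times. Store the matrix of medians of the real and imaginary parts of the coordinates. Except with probability $\beta/Q$, a majority of the calls are accurate, and then the stored matrix has error at most $\sqrt2\,b\delta$.

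For the analysis, draw these matrices in advance, independently for all entries, and replace each inaccurate one by the true value. This produces random $2b\delta$-tables that are independent of the algorithm's own coins. The runs with and without replacement agree until an inaccurate entry is first read. That happens with probability at most $Q\cdot\beta/Q=\beta$.
\end{proof}

\begin{proof}[Proof of Fact \ref{fact:forr}]
We use bent functions, as in \cite{GS25}. Let $N=4^r$, and index coordinates by $u=(u_1,u_2)\in\mathbb F_2^r\times\mathbb F_2^r$. For any $h:\mathbb F_2^r\to\mathbb F_2$, the vector $f(u)=(-1)^{u_1\cdot u_2+h(u_2)}$ satisfies $(Wf)(w)=(-1)^{w_1\cdot w_2+h(w_1)}$. Choose $h$, an invertible matrix $P$, a shift $a$ and a sign $\sigma$ uniformly at random. Put $x(u)=f(Pu+a)$ and $y=\sigma Wx$. Then
\[ y(w)=\sigma(-1)^{a\cdot P^{-\top}w}(Wf)(P^{-\top}w),\qquad\Phi(x,y)=\sigma. \]
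The answer to a query is masked by one value of $h$, at $(Pu+a)_2$ or at $(P^{-\top}w)_1$. Two fixed distinct queries use the same argument of $h$ with probability at most $2^{-r}$. So for a deterministic algorithm with $q$ distinct queries, and for either value of $\sigma$, every sequence of answers has probability at least $2^{-q}(1-q^22^{-r})$. The two distributions of answers are therefore within total variation distance $q^22^{-r}$. Determining $\sigma$ requires $q=\Omega(2^{r/2})=\Omega(N^{1/4})$.
\end{proof}

\end{document}
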